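\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,mathrsfs}
\let\mathcal\mathscr
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\cl}{\mathsf{cl}}

\begin{document}

\title{Ample cotangent bundles\\ beyond complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\PP$ be an $N$-dimensional smooth projective variety over an algebraically closed field of any characteristic, and let $\LL$ be a very ample line bundle. We prove that the zero locus of a generic section of a vector bundle $\EE$ of rank $\geqslant N/2$ has ample cotangent bundle as soon as $\EE\otimes\LL^{-12N^2}$ is globally generated. The split case gives Xie's {\sl General Debarre Ampleness Conjecture}. The same bound works for smooth degeneracy loci, and for inverse images of arbitrary smooth subvarieties under generic morphisms. Its order $N^2$ is optimal. In smaller codimension we obtain a similar result for exterior powers.

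Next, for generic complete intersections of large degrees in $\mathbb{P}^N$, we determine which symmetric powers of the cotangent bundle are very ample, up to a factor depending only on $N$. This disproves and corrects another conjecture of Xie.
\end{abstract}

\maketitle

\section{\bf Introduction}

Ampleness of the cotangent bundle is one of the strongest algebraic forms of hyperbolicity: over $\mathbb{C}$, it excludes entire curves and forces every subvariety to be of general type. Debarre~\cite{Deb} conjectured that it holds for the intersection of $c\geqslant N/2$ generic hypersurfaces of large degrees in $\mathbb{P}^N$. This was proved by Xie~\cite{Xie1}, with the degree bound $N^{N^2}$, and by Brotbek and Darondeau~\cite{BD}.

Throughout, $\PP$ is a smooth projective variety of dimension $N$ over an algebraically closed field $\mathbb{K}$ of any characteristic, and $\LL$ is a very ample line bundle on $\PP$. The word `generic' refers to a nonempty Zariski open set. Our starting point is the following

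\begin{Theorem}[{\cite[Theorem 1.4]{Xie2}}]\label{old}
Let $2c+r\geqslant N$, and let $\LL_1,\dots,\LL_{c+r}$ be ample line bundles almost proportional to $\LL$. For all large $d_1,\dots,d_{c+r}$ and generic $H_i\in|\LL_i^{d_i}|$, the cotangent bundle of $V=H_1\cap\dots\cap H_c$ is ample on $X=H_1\cap\dots\cap H_{c+r}$.
\end{Theorem}

Here `almost proportional' means that the ray of $\LL_i$ agrees with that of $\LL$ up to a relative error $3/(N^{N^2/2}-1)$. The {\sl General Debarre Ampleness Conjecture} of~\cite{Xie2} predicts that this hypothesis is unnecessary. We show that $V$ need not even be a complete intersection.

\begin{Theorem}\label{zero}
Let $\EE$ be a vector bundle of rank $c\geqslant1$ on $\PP$ such that $\EE\otimes\LL^{-12N^2}$ is globally generated, and let $S\subset\PP$ be a closed subset of dimension $\leqslant 2c$. Then the zero locus $V$ of a generic section of $\EE$ is smooth, and $\Omega_V$ is ample on $X=V\cap S$.

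In particular, Theorem~\ref{old} holds for arbitrary ample line bundles $\LL_1,\dots,\LL_{c+r}$.
\end{Theorem}

In fact, the zero section can be replaced by any {\sl cone} $\CC\subset\EE$, that is, by any nonempty closed subscheme of the total space which is stable under scalar multiplication. Only one invariant of $\CC$ matters.

\begin{Definition}
For $1\leqslant e\leqslant N$, the {\sl $e$-th tangential codimension} $\gamma_e(\CC)$ is the minimum, over $x\in\PP$, of the codimension in $\EE_x^{\,e+1}$ of:
\[
\big\{(z_0,z_1,\dots,z_e)\ \colon\ z_0\in\CC_x,\ \ z_1,\dots,z_e\in \mathrm{T}_{z_0}\CC_x\big\},
\]
where $\mathrm{T}_{z_0}\CC_x$ is the Zariski tangent space of the scheme-theoretic fibre $\CC_x$.
\end{Definition}

For the zero section, $\gamma_e=(e+1)c$. For a coherent sheaf $\GG$, let $\Gr_e(\GG)$ be the Grassmannian of its rank $e$ quotients, with universal quotient $\QQ$. When $e=1$, ampleness of $\det\QQ$ is by definition ampleness of $\GG$. For a vector bundle over $\mathbb{C}$ and any $e$, it is equivalent to ampleness of $\Lambda^e\GG$ (see~\cite{LN}). Here is our main result.

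\begin{Theorem}\label{main}
Let $\CC$ be a cone in a vector bundle $\EE$ on $\PP$, and set $\gamma=\gamma_e(\CC)$. Let $1\leqslant m\leqslant\min(N,\gamma)$, let $S\subset\PP$ be a closed subset of dimension $\leqslant m$, and let $t\geqslant0$ be rational. Assume that $\EE\otimes\LL^{-d}$ is globally generated for some integer:
\begin{equation}\label{bound}
d\ \geqslant\ 2+\frac{4m\,\big(e^2(t+3e)N-2\big)}{\gamma-m+1}.
\end{equation}
Then, for a generic section $F$ of $\EE$, with $V=F^{-1}(\CC)$ and $X=V\cap S$, the $\mathbb{Q}$-line bundle $\det\QQ\otimes\LL^{-t}$ is ample on $\Gr_e(\Omega_V|_X)$.
\end{Theorem}

Condition~\eqref{bound} holds whenever $d\geqslant4e^2(t+3e)Nm$. Thus $\Omega_V|_X$ is ample if $m\leqslant\gamma_1$ and $d\geqslant12Nm$. This bound does not involve the degree of $\PP$, the rank of $\EE$, or the degrees of the equations of $\CC$.

\begin{Corollary}\label{cor}
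Let $d\geqslant12N^2$.
\begin{itemize}
\item[\bf (i)] Let $Z\subset\mathbb{P}^M$, $M\geqslant N$, be any smooth subvariety of codimension $\geqslant N/2$. For a generic morphism $f\colon\PP\to\mathbb{P}^M$ with $f^*\OO(1)=\LL^d$, the inverse image $f^{-1}(Z)$ is smooth with ample cotangent bundle.
\item[\bf (ii)] Let $\mathcal{A},\mathcal{B}$ be vector bundles of ranks $k+a$, $k+b$, with $k\geqslant 0$ and $a,b\geqslant1$, such that $\mathcal{A}^\vee\otimes\mathcal{B}\otimes\LL^{-d}$ is globally generated. If $2ab\geqslant N$ and $(a+1)(b+1)>N$, the locus where a generic map $\mathcal{A}\to\mathcal{B}$ has rank $\leqslant k$ is smooth with ample cotangent bundle.
\end{itemize}
\end{Corollary}

For instance, every smooth surface in $\mathbb{P}^4$ acquires an ample cotangent bundle after pullback by an endomorphism given by generic forms of degree $192$.

For $e=1$, the hypothesis $m\leqslant\gamma$ cannot be weakened. In the limiting case $m=\gamma=2c$, the bound $12Nm$ is within a factor $48$ of the truth.

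\begin{Proposition}\label{sharp}
Let $\PP=\mathbb{P}^N$ and $d\geqslant2$.
\begin{itemize}
\item[\bf (i)] Let $\CC\subset\OO(d)^{\oplus M}$ be given by a fixed cone in $\mathbb{A}^M$. If $\dim S>\gamma_1(\CC)$, then $\Omega_V|_X$ is not ample for any $F$ such that $V$ has positive codimension.
\item[\bf (ii)] Let $V$ be the intersection of $c$ generic hypersurfaces of degree $d$, and let $S$ be irreducible of dimension $m=2c\geqslant2$. If $\Omega_V|_X$ is nef, then $d>1+Nm/4$.
\end{itemize}
\end{Proposition}

We can also strengthen the conclusion of Theorem~\ref{old}. Consider hypersurfaces of degrees $d_1,\dots,d_{c+r}$ in $\mathbb{P}^N$, with $c+r<N\leqslant 2c+r$. In characteristic zero and for large degrees, Xie~\cite[Theorem 1.4]{Xie1} showed that $\Sym^\kappa\,\Omega_V|_X$ is generically very ample for:
\[
\kappa\ \geqslant\ 16\,\Big(\sum_{i\leqslant c}d_i+\sum_{i\leqslant c+r}d_i\Big)^2,
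\]
and he conjectured a bound independent of the degrees~\cite[Conjecture 1.5 (iii)]{Xie1}. The correct order of magnitude turns out to be:
\[
\rho\ :=\ \min_{(I,J)}\ \frac{\max_{i\in I}d_i}{\min_{j\in J}d_j},
\]
where $I\subset\{1,\dots,c+r\}$ and $J\subset I\cap\{1,\dots,c\}$ satisfy $|I|+|J|=N$. When $N=2c$ and $r=0$, this is the ratio of the largest degree to the smallest.

\begin{Theorem}\label{very}
For generic hypersurfaces in $\mathbb{P}^N$ as above:
\begin{itemize}
\item[\bf (i)] if $d_1,\dots,d_c\geqslant24N^2$, then $\Sym^\kappa\,\Omega_V|_X$ is very ample for all $\kappa\geqslant8N^3\rho$;
\item[\bf (ii)] $\HH^0(X,\Sym^\kappa\,\Omega_V|_X)=0$ for all $1\leqslant\kappa\leqslant\rho/N$.
\end{itemize}
\end{Theorem}

So the conjectured uniform bound fails already for surfaces in $\mathbb{P}^4$. It holds on a set of large multidegrees exactly when $\rho$ stays bounded. We do not claim that the powers of $N$ in Theorem~\ref{very} are optimal, nor that~\eqref{bound} has the optimal order when $e>1$ or $\gamma>m$.

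Section~\ref{strategy} compares our approach with earlier ones. Section~\ref{cones} sets up the cycle classes that we use, and Section~\ref{slicing} proves the key inequality for them. Section~\ref{applications} derives all the results stated above, using two cohomological statements which are proved in Section~\ref{details}.

\section{\bf General Strategy}\label{strategy}

The proofs in~\cite{Xie1,Xie2,BD} follow Brotbek~\cite{Bro2}. One writes explicit symmetric differential forms on Fermat-type complete intersections, and then controls their base locus. Along these lines, Deng~\cite{Deng} lowered the degree bound to $16c^2(2N)^{2N+2c}$, and Etesse~\cite{Ete} treated Schur powers with $e$ rows for complete intersections with $(e+1)c\geqslant N$.

A second approach starts from Siu's numerical criterion for bigness. Brotbek~\cite{Bro1} used it for surfaces. Coskun and Riedl~\cite{CR} used it for $n$-dimensional complete intersections in $\mathbb{P}^N$ of codimension $c\geqslant2n-2$, and obtained a bound quadratic in $n$. There the criterion is applied to the whole of $\mathbb{P}(\Omega_X)$, and removing the base locus costs extra codimension. To our knowledge, neither approach has been carried out for the loci of Corollary~\ref{cor} or for non-split bundles.

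We apply Siu's criterion to the unknown bad locus instead. If every member of our family carried a curve of too small degree, these curves would sweep out a cone $\ZZ$ in the universal family. To $\ZZ$ we attach its cone class, in the sense of Fulton and Lazarsfeld~\cite{FL}, and Siu's criterion gives one inequality for this class. On the other hand, slicing $\ZZ$ along the filtration of polynomials by their order of vanishing gives the opposite inequality, whatever $\ZZ$ may be.

Two ingredients are borrowed. The fact that polynomials vanishing at a point form an only slightly negative bundle goes back to the work of Clemens, Ein~\cite{Ein} and Voisin~\cite{Voi}. Our estimate on elementary symmetric functions is modelled on the one in~\cite{CR}.

We shall use the following two standard results, valid in any characteristic.
\begin{itemize}
\item[\bf (S)] If $A,B$ are nef $\mathbb{Q}$-divisors on a projective variety of dimension $q$, and if $A^q>q\,A^{q-1}B$, then $A-B$ is big~\cite[Theorem 2.2.15]{Laz}.
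\item[\bf (G)] For a line bundle on a proper family, ampleness on the fibre is an open condition on the base~\cite[9.6.4]{EGA}.
\end{itemize}

\section{\bf Cones Produce Cycle Classes}\label{cones}

\subsection{Tangent flags}
Let $\pi\colon Y\to S$ be the bundle of flags:
\[
y=(x,\ T_1\subset\dots\subset T_e\subset\mathrm{T}_x\PP)
\qquad{\scriptstyle(x\,\in\,S,\ \dim T_l\,=\,l)}.
\]
Its fibres have dimension $\leqslant eN-1$, so $\dim Y\leqslant(e+1)N-1$. Let $\QQ_l$ be the bundle with fibres $T_l^\vee$, with $\QQ_0=0$. Write $L=c_1(\pi^*\LL)$, and set:
\[
\xi_l:=c_1(\QQ_l)-c_1(\QQ_{l-1}),\qquad
\sigma_l:=c_1(\QQ_l)+(l+1)L,\qquad
\sigma:=\sigma_1+\dots+\sigma_e.
\]
For $e=1$, we simply have $Y=\mathbb{P}(\Omega_\PP|_S)$, and $\sigma$ is the Serre class of $\Omega_\PP\otimes\LL^2$.

Embed $\PP$ by $H:=\HH^0(\PP,\LL)$. A point $y$ determines linear spaces $\{x\}=\Pi_0\subset\Pi_1\subset\dots\subset\Pi_e$, where $\Pi_l$ has direction $T_l$. Let $\mathcal{K}_l\subset H\otimes\OO_Y$ be the bundle of linear forms vanishing on $\Pi_l$. The quotient is an extension of $\LL$ by $\QQ_l\otimes\LL$. It has rank $l+1$ and determinant $\OO(\sigma_l)$, so Cramer's rule gives a surjection:
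\begin{equation}\label{cramer}
\Lambda^{l+2}H\otimes\OO(-\sigma_l)\ \twoheadrightarrow\ \mathcal{K}_l
\qquad{\scriptstyle(l\,=\,0\,\cdots\,e)}.
\end{equation}

Each $\sigma_l$ is the pullback of the Pl\"ucker class under $y\mapsto\Pi_l$, hence is nef. The map $y\mapsto(\Pi_0,\dots,\Pi_e)$ is injective, so $\sigma+L$ is ample. The map $y\mapsto(\Pi_1,\dots,\Pi_e)$ has fibres of dimension $\leqslant1$, because $x$ lies on the line $\Pi_1$. Therefore:
\begin{equation}\label{positive}
\sigma^{p-1}(\sigma+L)\cdot Z>0
\quad\text{for every subvariety }Z\subset Y\text{ of dimension }p\geqslant1.
\end{equation}

\subsection{Three rules}
Let $\VV$ be a vector bundle on $Y$. Pullback identifies the Chow groups of $Y$ with those of $\VV$~\cite[Theorem 3.3]{Ful}. For a cycle $\ZZ$ on $\VV$, let $\cl_\VV(\ZZ)$ be the corresponding class on $Y$. It is the intersection of $\ZZ$ with the zero section, and it has dimension $\dim\ZZ-\operatorname{rank}\VV$. For a subvariety $\ZZ\subset\VV$, we have the following rules~\cite[\S\S 2.6, 3.3, 6.1, 6.2]{Ful}.

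\begin{itemize}
\item[\bf (R1)] If $\phi\colon\widetilde\VV\to\VV$ is a surjection of bundles, then $\cl_\VV(\ZZ)=\cl_{\widetilde\VV}(\phi^{-1}\ZZ)$.
\item[\bf (R2)] If $0\to\VV'\to\VV\to\VV''\to0$ is exact, then $\cl_\VV(\ZZ)$ is the class in $\VV''\oplus\VV'$ of the normal cone of $\ZZ\cap\VV'$ in $\ZZ$.
\item[\bf (R3)] Suppose moreover that $\VV''$ is a line bundle. If $\ZZ\subset\VV'$, then $\cl_\VV(\ZZ)=c_1(\VV'')\cdot\cl_{\VV'}(\ZZ)$. Otherwise, $\cl_\VV(\ZZ)=\cl_{\VV'}(\ZZ\cap\VV')$, where $\ZZ\cap\VV'$ is the effective divisor cut on $\ZZ$.
\end{itemize}

\section{\bf A Slicing Trick}\label{slicing}

In this section we keep the hypotheses of Theorem~\ref{main}, and we assume that $\EE=(\LL^d)^{\oplus M}$. For a section $F$, with $V=F^{-1}(\CC)$, set:
\[
W_F:=\big\{y\in Y\ \colon\ x\in V,\ T_e\subset\mathrm{T}_xV\big\}.
\]
We let $F$ run through $U:=(\Sym^dH)^{\oplus M}$. The closed set $\{(y,F)\colon y\in W_F\}\subset Y\times U$ is stable under scalars. Hence it also defines a closed subset:
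\[
\mathcal{W}\ \subset\ \VV:=U\otimes\OO_Y(\sigma).
\]

\begin{Proposition}\label{decomposition}
For every subvariety $\ZZ\subset\mathcal{W}$, the class $\cl_\VV(\ZZ)$ is a nonnegative linear combination of classes of the same dimension and of the form:
\begin{equation}\label{term}
(\sigma-2L)^s\,(\sigma-\sigma_e)^{s'}\,(L+B_1)\cdots(L+B_a)\cdot[T],
\end{equation}
where $T\subset Y$ is a subvariety, all $B_i$ and all $\frac{2}{d-2}\,\sigma-B_i$ are nef, and:
\begin{equation}\label{many}
a\ \geqslant\ \dim\pi(T)+\gamma-m.
\end{equation}
\end{Proposition}

\begin{proof}
{\em Step 1: the filtration.}
Evaluation at $x$ is a surjection $\VV\to\VV'':=\OO(\sigma+dL)^{\oplus M}$, with kernel $\VV'$. Differentiation along $T_e$ is a surjection $\VV'\to\QQ_e(\sigma+dL)^{\oplus M}$, with kernel $\mathcal{K}$. A polynomial which vanishes at $x$, together with its derivatives along $T_e$, lies in the ideal $I(\Pi_e)+I(\Pi_0)^2$. By~\eqref{cramer}, it follows that:
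\begin{equation}\label{kernel}
\mathcal{K}\text{ is a quotient of a direct sum of copies of }\OO(\sigma-\sigma_e)\text{ and }\OO(\sigma-2L).
\end{equation}

A {\sl frame} at $y$ consists of generators of $\LL$ and $\OO(\sigma)$ at $y$, and of a basis $v_1,\dots,v_e$ of $T_e$ adapted to the flag. A frame attaches to each vector of $\VV_0:=\VV''\oplus\VV'$ over $y$ a point:
\[
(x,z_0,z_1,\dots,z_e)\ \in\ S\times(\mathbb{A}^M)^{e+1}.
\]
Here $z_0$ is the $\VV''$-component, and $z_l$ is the derivative along $v_l$ of the $\VV'$-component. The {\sl shadow} of a subvariety of $\VV_0$ is the closure of the set of all points so obtained, using all frames. It is irreducible, since frames form a torsor under a connected group.

Since $\CC$ is a cone, its fibres $\CC_x$ are well defined subschemes of $\mathbb{A}^M$. Let $\mathcal{T}\subset S\times(\mathbb{A}^M)^{e+1}$ be the closed set where $z_0\in\CC_x$ and $z_1,\dots,z_e\in\mathrm{T}_{z_0}\CC_x$. With $R:=(e+1)M$, the definition of $\gamma$ gives:
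\begin{equation}\label{dimT}
\dim\mathcal{T}\ \leqslant\ m+R-\gamma.
\end{equation}

{\em Step 2: passing to the normal cone.}
Locally, $\CC$ is defined by equations $g(x,z)$ which are homogeneous in $z$. Choose a local trivialization of $\LL$ on $\PP$ and a local frame on $Y$. Then $z_0=F(x)$ and $z_l=\mathrm{d}F(v_l)$ are part of a system of linear coordinates on $\VV$, and $\VV'=\{z_0=0\}$. The set $\mathcal{W}$ is defined by:
\[
g(x,z_0)=0,\qquad
\partial_zg(x,z_0)\cdot z_l+\partial_xg(x,z_0)\cdot v_l=0
\qquad{\scriptstyle(l\,=\,1\,\cdots\,e)}.
\]
In the last equation, the two terms are homogeneous in $z_0$, of degrees $\deg g-1$ and $\deg g$ respectively. Hence $g$ and all $\partial_zg\cdot z_l$ vanish on the normal cone of $\ZZ\cap\VV'$ in $\ZZ$. In other words, every component $\ZZ_0\subset\VV_0$ of this normal cone has its shadow inside $\mathcal{T}$. By (R2), it suffices to decompose $\cl_{\VV_0}(\ZZ_0)$.

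{\em Step 3: slicing.}
Order the $R$ scalar coordinates by listing those of $z_0$, then those of $z_1$, and so on. The vanishing of the first $i$ coordinates does not depend on the frame. It defines subbundles:
\[
\VV_0\supset\VV_1\supset\dots\supset\VV_R=\mathcal{K}.
\]
The successive quotients are line bundles, and their first Chern classes are:
\begin{align*}
&\sigma+dL,\\
&\sigma+\xi_1+dL=(d-2)L+(\sigma+\sigma_1),\\
&\sigma+\xi_l+dL=(d-1)L+(\sigma+\sigma_l-\sigma_{l-1})
\qquad{\scriptstyle(l\,=\,2\,\cdots\,e)}.
\end{align*}
Each of these is a positive multiple of some $L+B$, with $B$ and $\frac{2}{d-2}\,\sigma-B$ nef.

Apply (R3) $R$ times, splitting into irreducible components at each step. This writes $\cl_{\VV_0}(\ZZ_0)$ as a sum over chains of subvarieties $\ZZ_0\supset\ZZ_1\supset\dots\supset\ZZ_R$ with $\ZZ_i\subset\VV_i$. If $\ZZ_i=\ZZ_{i-1}$ for exactly $a$ indices $i$, the chain contributes a positive multiple of:
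\[
(L+B_1)\cdots(L+B_a)\cdot\cl_{\mathcal{K}}(\ZZ_R).
\]
For each of the other $R-a$ indices, the $i$-th coordinate vanishes on the shadow of $\ZZ_i$ but not on that of $\ZZ_{i-1}$. So the dimension of the shadow drops at least $R-a$ times. By~\eqref{dimT}, the image of $\ZZ_R$ in $S$ has dimension at most $m-\gamma+a$.

Lastly, use (R1) to pull $\ZZ_R$ back to the direct sum in~\eqref{kernel}, and apply (R3) until the rank is zero. This writes $\cl_{\mathcal{K}}(\ZZ_R)$ as a sum of classes $(\sigma-2L)^s(\sigma-\sigma_e)^{s'}\cdot[T]$, where $T$ lies in the image of $\ZZ_R$ in $Y$. Thus~\eqref{many} holds.
\end{proof}

The factors $\sigma-2L$ in~\eqref{term} need not be nef. But by~\eqref{many}, the factors $L+B_i$ use up all the dimensions of $\pi(T)$, and this makes $L$ numerically tiny compared with $\sigma$. To quantify this, set:
\[
\lambda_0:=\frac{e(e+3)+(e+1)\,t}{2},\qquad \beta:=(e+1)N\lambda_0.
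\]

\begin{Proposition}\label{key}
If $\ZZ\subset\mathcal{W}$ is a subvariety of dimension $\dim U+p$ with $p\geqslant1$, then:
\[
\sigma^{p-1}(\sigma-\beta L)\cdot\cl_\VV(\ZZ)\ \geqslant\ 0.
\]
\end{Proposition}

\begin{proof}
It suffices to treat one $p$-dimensional class~\eqref{term}. Write it as $(\sigma-2L)^s\cdot\Theta$, and set:
\[
\mu_j:=\sigma^{p+s-j}L^j\cdot\Theta\ \geqslant0
\qquad{\scriptstyle(j\,=\,0\,\cdots\,p+s)},
\qquad\qquad
\theta:=\frac{2m}{(\gamma-m+1)(d-2)}.
\]
We claim that $\mu_{j+1}\leqslant\theta\,\mu_j$. Let $E_k$ be the $k$-th elementary symmetric function of $B_1,\dots,B_a$. Then $\mu_j=\sum_k\mu_{j,k}$, where:
\[
\mu_{j,k}:=\sigma^{p+s-j}\,L^{j+a-k}\,E_k\,(\sigma-\sigma_e)^{s'}\cdot[T]\ \geqslant0.
\]
If $\mu_{j+1,k}\neq0$, then $j+1+a-k\leqslant\dim\pi(T)$. This gives $a-k+1\leqslant m$, and by~\eqref{many} it also gives $k\geqslant\gamma-m+1$. Now use the identity:
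\[
k\,E_k=\sum_{|I|=k-1}\Big(\prod_{i\in I}B_i\Big)\sum_{i\notin I}B_i,
\]
and bound each $B_i$ in the last sum by $\frac2{d-2}\,\sigma$. We obtain:
\[
\mu_{j+1,k}\ \leqslant\ \frac{a-k+1}{k}\cdot\frac{2}{d-2}\cdot\mu_{j,k-1}\ \leqslant\ \theta\,\mu_{j,k-1}.
\]
Summing over $k$ proves the claim.

Next, $p+s\leqslant\dim T-a\leqslant\dim T-\dim\pi(T)\leqslant eN-1$, so that $s\leqslant eN-2$. Hence:
\[
\beta+2s\ \leqslant\ \frac N2\Big(e(e^2+4e+7)+(e+1)^2t\Big)-4\ \leqslant\ 2\big(e^2(t+3e)N-2\big).
\]
By~\eqref{bound}, this yields $(\beta+2s)\,\theta\leqslant1$.

Finally, let $b_j$ be the $j$-th elementary symmetric function of the $s+1$ numbers $\beta,2,\dots,2$. Then $b_{j+1}\leqslant(\beta+2s)\,b_j$, so the nonnegative sequence $b_j\mu_j$ is nonincreasing. Therefore:
\[
\sigma^{p-1}(\sigma-\beta L)(\sigma-2L)^s\cdot\Theta=\sum_{j=0}^{s+1}(-1)^j\,b_j\,\mu_j\ \geqslant\ 0.\qedhere
\]
\end{proof}

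\section{\bf Applications of the Slicing Trick}\label{applications}

\subsection{Proof of Theorem~\ref{main}}
By (G), the sections $F$ satisfying the conclusion form an open set, and we only need to show that it is nonempty. So we may enlarge $\mathbb{K}$ and assume it uncountable. Choose a surjection $(\LL^d)^{\oplus M}\to\EE$ and replace $\CC$ by its inverse image. This changes neither $\gamma$ nor the schemes $V$. Thus we are in the setting of Section~\ref{slicing}.

Fix a rational number $\lambda>\lambda_0$ such that:
\begin{equation}\label{slack}
\big((e+1)N-1\big)\,\lambda<\beta.
\end{equation}
Call an irreducible curve $C\subset Y$ {\sl bad} if $(\sigma-\lambda L)\cdot C<0$. We first show that some $W_F$ contains no bad curve. Suppose the contrary.

\smallskip
{\em Step 1: the bad locus.}
Let $\mathbb{P}^n$ be the space of lines in $U$, with hyperplane class $h$. The relative Hilbert scheme of the family $\{W_F\}$ over $\mathbb{P}^n$ has countably many components. So there is a flat family of bad curves, over an irreducible base which dominates $\mathbb{P}^n$. Let $\overline\ZZ\subset Y\times\mathbb{P}^n$ be the closure of the image of its total space. This is an irreducible variety of dimension $n+p$ with $p\geqslant1$, and it dominates $\mathbb{P}^n$. Through every point of a dense open subset $\ZZ^\circ$ there passes a curve $C\times\{[F]\}\subset\overline\ZZ$ with $C$ bad.

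For $\alpha=0,\dots,n$, choose a generic linear subspace $\Lambda\subset\mathbb{P}^n$ of dimension $\alpha$. Then $\overline\ZZ\cap(Y\times\Lambda)$ has pure dimension $p+\alpha$, and each of its components meets $\ZZ^\circ$. A generic point of a component lies in $\ZZ^\circ$ and on no other component, so the above curve through this point stays in the component. Let $Z_\alpha$ be the pushforward to $Y$ of the intersection cycle. It is effective, bad curves are dense in each of its components, and $Z_0\neq0$.

Hence $\sigma-\lambda L$ is big on no component of $Z_\alpha$. By (S), and since $\dim Y\leqslant(e+1)N-1$:
\begin{equation}\label{siu}
\sigma^{p+\alpha}\cdot Z_\alpha\ \leqslant\ \big((e+1)N-1\big)\,\lambda\ \sigma^{p+\alpha-1}L\cdot Z_\alpha.
\end{equation}

{\em Step 2: the contradiction.}
Identify $Y\times\mathbb{P}^n$ with the bundle of lines in $\VV$, and let $\ZZ\subset\mathcal{W}$ be the cone over $\overline\ZZ$. It has dimension $\dim U+p$, and it is the birational image of the tautological line bundle over $\overline\ZZ$. The quotient of $\VV$ by this line bundle is $\big(U/\OO_{\mathbb{P}^n}(-1)\big)\otimes\OO(\sigma)$, whose top Chern class is $\sum_\alpha\sigma^\alpha h^{n-\alpha}$. Pushing forward to $Y$, we get:
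\[
\cl_\VV(\ZZ)=\sum_{\alpha=0}^n\sigma^\alpha\cdot Z_\alpha.
\]
Consider the two nonnegative numbers:
\[
A:=\sum_\alpha\sigma^{p+\alpha}\cdot Z_\alpha,\qquad
B:=\sum_\alpha\sigma^{p+\alpha-1}L\cdot Z_\alpha.
\]
Proposition~\ref{key} and~\eqref{siu} give:
\[
\beta\,B\ \leqslant\ A\ \leqslant\ \big((e+1)N-1\big)\,\lambda\,B.
\]
By~\eqref{slack}, this forces $A=B=0$. But $A+B\geqslant\sigma^{p-1}(\sigma+L)\cdot Z_0>0$ by~\eqref{positive}. Hence there is a section $F$ for which $\sigma-\lambda L$ is nef on $W_F$.

\smallskip
{\em Step 3: from flags to the Grassmannian.}
Define $t'>t$ by $2\lambda=e(e+3)+(e+1)\,t'$. We claim that $c_1(\QQ)-t'L$ is nef on $\Gr_e(\Omega_V|_X)$. For $e=1$, this is what we have just proved. In general, $W_F$ is the bundle of complete flags of $\QQ$ over $\Gr_e(\Omega_V|_X)$, and:
\[
\sigma-\lambda L=D+\frac{e+1}2\,\big(c_1(\QQ)-t'L\big),
\qquad
D:=\sum_{l=1}^ec_1(\QQ_l)-\frac{e+1}2\,c_1(\QQ).
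\]
Pull this flag bundle back to a smooth projective curve $C$ mapping to the Grassmannian. The top self-intersection of $D$ is a universal multiple of $\deg_C\QQ$. It is unchanged when $\QQ$ is twisted by a line bundle, so it is zero. As $D$ is ample on the fibres, the top self-intersection of the nef class $\sigma-\lambda L$ is a positive multiple of $(c_1(\QQ)-t'L)\cdot C$. This proves the claim.

Since $c_1(\QQ)+(e+2)L=\sigma_e+L$ is ample on the Grassmannian and $t<t'$, the class $c_1(\QQ)-tL$ is ample. \qed

\subsection{Proof of Theorem~\ref{zero} and Corollary~\ref{cor}}
We take $e=1$ and $t=0$, so that $d\geqslant12N^2$ implies~\eqref{bound}. We use the following cones.
\begin{itemize}
\item For Theorem~\ref{zero}, take the zero section. Then $\gamma_1=2c$, and we take $m=\min(N,2c)$.
\item For Corollary~\ref{cor} (i), take the affine cone over $Z$ inside $(\LL^d)^{\oplus(M+1)}$. Its fibres are smooth away from the vertex, so $\gamma_1\geqslant\min(2\operatorname{codim}Z,\,M+1)\geqslant N$.
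\item For Corollary~\ref{cor} (ii), take the maps of rank $\leqslant k$ inside $\mathcal{A}^\vee\otimes\mathcal{B}$. Its fibres are smooth of codimension $ab$ away from the maps of rank $<k$, which have codimension at least $(a+1)(b+1)$. Again $\gamma_1\geqslant N$.
\end{itemize}
In the last two cases we take $S=\PP$. Theorem~\ref{main} gives the ampleness.

As for smoothness, in each case $\CC$ is smooth over $\PP$ away from a subset of codimension $>N$ in $\EE$. The sections of $\EE$ generate $1$-jets. At a given point of $\PP$, it is therefore a condition of codimension $>N$ on $F$ to meet this subset, or to fail to be transverse to $\CC$. So the generic $V$ is smooth.

Lastly, let $\LL_1,\dots,\LL_{c+r}$ be arbitrary ample line bundles with $2c+r\geqslant N$. We may assume $c\geqslant1$. For all large $d_i$, the bundles $\LL_i^{d_i}\otimes\LL^{-12N^2}$ are globally generated. Take $\EE=\bigoplus_{i\leqslant c}\LL_i^{d_i}$ and $S=H_{c+1}\cap\dots\cap H_{c+r}$ with generic $H_i$, so that $\dim S\leqslant2c$. This gives one ample example, and (G) concludes. \qed

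\subsection{Proof of Proposition~\ref{sharp}}\label{sharpness}
{\bf (i)} Choose coordinates with $[1:0:\dots:0]\notin V$. The tangent scheme of the given cone has a component of codimension $\gamma_1$ in $\mathbb{A}^M\times\mathbb{A}^M$. This component is stable under scaling each factor separately. Its inverse image under $(F,\partial F/\partial x_0)$ is therefore a cone in $\mathbb{A}^{N+1}$, which contains $0$ and has codimension $\leqslant\gamma_1$. Since $\dim S>\gamma_1$, the projectivization of this cone meets $S$ in a set containing a curve $C$. Then $C\subset X$, and the twisted vector field $\partial/\partial x_0$ is nonzero and tangent to $V$ along $C$. So $\OO_C(-1)$ is a quotient of $\Omega_V|_C$.

{\bf (ii)} Here $\dim X=c$. Let $\JJ$ be the cokernel of the Jacobian matrix $\OO_X(1-d)^{\oplus c}\to\OO_X^{\oplus(N+1)}$. By the Euler sequence, $\JJ(-1)$ is an extension of $\OO_X$ by $\Omega_V|_X$, hence is nef. Let $h,\eta$ be the hyperplane classes of the two factors of $X\times\mathbb{P}^N$. The $N$-dimensional subscheme $\mathbb{P}(\JJ)$ has class $(\eta+(d-1)h)^c$, so on it:
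\[
\eta^{N-k}h^k=\binom ck(d-1)^{c-k}\deg X.
\]
For $0\leqslant u\leqslant1$, the class $\eta-uh$ is nef on $\mathbb{P}(\JJ)$. So $f(u):=(\eta-uh)^N$ satisfies $f\geqslant0$ and $f'''\leqslant0$ on $[0,1]$. With $w:=Ncu/(d-1)$, Taylor's formula gives:
\[
0\ \leqslant\ \frac{f(u)}{f(0)}\ \leqslant\ 1-w+\frac{(N-1)(c-1)}{4Nc}\,w^2.
\]
The right-hand side is negative at $w=2$. Hence $Nc/(d-1)<2$. \qed

\subsection{Proof of Theorem~\ref{very} (i)}
Choose $(I,J)$ realizing $\rho=D/\delta$, where $D=\max_Id_i$ and $\delta=\min_Jd_j$. Set:
\[
V'=\bigcap_{j\in J}H_j,\qquad S=\bigcap_{i\in I\setminus J}H_i,\qquad X'=V'\cap S.
\]
These are smooth, with $\dim S=2|J|\leqslant N$ and $\dim X'=|J|$. Let $\GG=\Omega_{V'}|_{X'}$, and let $\xi$ be the Serre class of $\mathbb{P}(\GG)$.

The number $t:=\delta/(8N^2)$ is at least $3$, so $\delta\geqslant4(t+3)N^2$. Apply Theorem~\ref{main} to the zero section of $\bigoplus_J\OO(d_j)$. It shows that $\xi-tL$ is ample for generic hypersurfaces.

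By adjunction, $K_{X'}+\det\GG+(|J|+1)L=bL$ with $b\leqslant\sum_Id_i+\sum_Jd_j\leqslant ND$. For $\kappa\geqslant8N^3\rho$ we have $\kappa t\geqslant ND$. So Proposition~\ref{generation} below shows that $(\Sym^\kappa\GG)(-1)$ is globally generated. Since $X\subset X'$ and $\Omega_V|_X$ is a quotient of $\GG|_X$, the bundle $\Sym^\kappa\,\Omega_V|_X$ is a quotient of a sum of copies of $\OO_X(1)$. Hence it is very ample. \qed

\subsection{Proof of Theorem~\ref{very} (ii)}\label{lower}
We refine the Koszul argument behind the classical vanishing theorems~\cite{BR,Sch}, by treating the equations of small degree separately. For $I\subset\{1,\dots,c+r\}$, let $X_I=\bigcap_IH_i$, which is smooth. Let $W_I\subset\mathbb{P}^N\times\mathbb{P}^N$ be the complete intersection:
\[
F_i(x)=0\quad{\scriptstyle(i\,\in\,I)},
\qquad\qquad
\sum_{k=0}^Ny_k\,\frac{\partial F_i}{\partial x_k}(x)=0\quad{\scriptstyle(i\,\in\,I,\ i\,\leqslant\,c)},
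\]
where $F_i$ defines $H_i$. Thus $W_I=\mathbb{P}(\JJ_I)$, where $\JJ_I$ is the vector bundle on $X_I$ given by:
\[
0\longrightarrow\bigoplus_{i\in I,\ i\leqslant c}\OO(1-d_i)\longrightarrow\OO^{\oplus(N+1)}\longrightarrow\JJ_I\longrightarrow0.
\]
When $I$ is the full index set, $\Omega_V|_X$ is a subbundle of $\JJ_I(-1)$, as in Subsection~\ref{sharpness}. So it suffices to prove that $\HH^0(W_I,\OO(-\kappa,\kappa))=0$ for this $I$.

This vanishing is clear for $I=\emptyset$. We add the indices one at a time, in order of increasing degree. Suppose that it holds for $I'$, and let $I=I'\cup\{i\}$, so that $D:=d_i$ is the largest degree in $I$. Set:
\[
\delta:=\frac{D}{\kappa N},\qquad
I_0:=\{k\in I\colon d_k\leqslant\delta\}\subset I',\qquad
J:=(I\setminus I_0)\cap\{1,\dots,c\}.
\]
We have $|I|+|J|<N$. Otherwise, as $|I|<N$, some nonempty $J'\subset J$ would satisfy $|I|+|J'|=N$, and then $\rho<D/\delta=\kappa N$, against the hypothesis.

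Therefore $W_I$ is cut out in $W_{I_0}$ by $b:=|I|-|I_0|+|J|<N-|I_0|$ equations. Among them, $w\in\{1,2\}$ belong to the index $i$. Apply Proposition~\ref{vanishing} below to $I_0$, and use the Koszul complex of the other $b-w$ equations. We obtain:
\[
\HH^q\big(W_{I'},\OO(-j,l)\big)=0
\qquad{\scriptstyle(q\,\leqslant\,w,\ \ j\,\geqslant\,D,\ \ l\,\leqslant\,\kappa)}.
\]
The ideal sheaf of $W_I$ in $W_{I'}$, twisted by $\OO(-\kappa,\kappa)$, has a Koszul resolution with $w$ terms, each of which is a sum of such line bundles. So its $\HH^1$ vanishes. Hence every section of $\OO(-\kappa,\kappa)$ on $W_I$ extends to $W_{I'}$, and is zero. \qed

\section{\bf Some Technical Details}\label{details}

\subsection{Global generation}
In positive characteristic, the next proof replaces Kodaira vanishing by the trace of Frobenius, following Keeler~\cite{Kee}.

\begin{Proposition}\label{generation}
Let $\GG$ be a vector bundle of rank $g$ on a smooth projective variety $X$ of dimension $n$. Let $L$ be a very ample divisor, let $\xi$ be the Serre class of $\pi\colon W=\mathbb{P}(\GG)\to X$, and let $\kappa\geqslant0$. If:
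\[
(\kappa+g)\,\xi-\pi^*\big(K_X+\det\GG+(n+1)L\big)
\]
is ample, then $(\Sym^\kappa\GG)(-L)$ is globally generated.
\end{Proposition}

\begin{proof}
Set $A:=\kappa\xi-\pi^*L-K_W$, so that our sheaf is $\pi_*\,\omega_W(A)$. By hypothesis, $A-i\,\pi^*L$ is ample for $0\leqslant i\leqslant n$. In characteristic zero, Kodaira vanishing on $W$ shows that the sheaf is $0$-regular with respect to $L$. So it is globally generated~\cite[Theorem 1.8.5]{Laz}.

In positive characteristic, let $\Phi$ be the absolute $q$-th power Frobenius of $W$. The trace $\Phi_*\omega_W\to\omega_W$ is dual to $\OO_W\to\Phi_*\OO_W$. It splits over every affine open set of $X$ which trivializes $\GG$, because the product of a smooth affine variety and a projective space is Frobenius split. Hence it induces a surjection:
\[
\pi_*\Phi_*\,\omega_W(qA)\ \twoheadrightarrow\ \pi_*\,\omega_W(A).
\]
For $q\gg1$ and $1\leqslant i\leqslant n$, Serre vanishing gives:
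\[
\HH^i\big(X,(\pi_*\Phi_*\,\omega_W(qA))(-iL)\big)=\HH^i\big(W,\omega_W(q(A-i\,\pi^*L))\big)=0.
\]
So the source of the surjection is $0$-regular, and therefore globally generated.
\end{proof}

\subsection{An effective vanishing}
We keep the notation of Subsection~\ref{lower}.

\begin{Proposition}\label{vanishing}
Let $\kappa\geqslant1$, and let $\delta>0$ be a real number with $d_i\leqslant\delta$ for all $i\in I$. Then:
\[
\HH^q\big(W_I,\OO(-j,l)\big)=0
\qquad{\scriptstyle(q\,<\,N-|I|,\ \ j\,\geqslant\,\kappa N\delta,\ \ l\,\leqslant\,\kappa)}.
\]
\end{Proposition}

\begin{proof}
Set $n=N-|I|=\dim X_I$. The fibres of $W_I\to X_I$ are projective spaces of dimension $\geqslant n$, which settles the case $l<0$. For $l\geqslant0$, the group is $\HH^q(X_I,(\Sym^l\JJ_I)(-j))$.

Let $\mathcal{N}=\bigoplus_{i\in I,\,i\leqslant c}\OO(d_i-1)$, of rank $a\leqslant|I|$. Then $\JJ_I^\vee$ is the kernel of a surjection $\OO^{\oplus(N+1)}\to\mathcal{N}$. The Buchsbaum--Rim complex of a surjection of vector bundles is exact~\cite[A2.6]{Eis}. Dualizing it, we get a resolution:
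\[
0\to\JJ_I\to\mathcal{F}^0\to\mathcal{F}^1\to\cdots,
\]
where $\mathcal{F}^k$ is a direct sum of copies of $\det\mathcal{N}\otimes\Sym^k\mathcal{N}$. For $k<n$, the bundle $\mathcal{F}^k$ is thus a sum of line bundles of degrees $\leqslant(a+k)\,\delta<N\delta$.

Let $\mathcal{S}_k$ be the kernel of $\mathcal{F}^k\to\mathcal{F}^{k+1}$, so that $\mathcal{S}_0=\JJ_I$ and $\mathcal{F}^k/\mathcal{S}_k=\mathcal{S}_{k+1}$. Say that a bundle has {\sl level} $k$ if it is of the form:
\[
\GG=\bigotimes_\nu\Sym^{l_\nu}\mathcal{S}_{k_\nu},
\qquad\text{with }\sum_\nu l_\nu=l\ \text{ and all }k_\nu\leqslant k.
\]
We show by induction on $q$ that $\HH^q(X_I,\GG(-j))=0$ whenever $q+k<n$.

Embed $\GG$ in $\GG':=\bigotimes_\nu\Sym^{l_\nu}\mathcal{F}^{k_\nu}$. The bundle $\GG'(-j)$ is a sum of negative line bundles on a complete intersection of dimension $n>q$, so its $\HH^q$ vanishes. This settles $q=0$. For $q>0$, the quotient $\GG'/\GG$ is filtered by bundles of level $k+1$, so $\HH^{q-1}(X_I,(\GG'/\GG)(-j))=0$ by induction. This proves the assertion, and the case $k=0$ is the proposition.
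\end{proof}

\end{document}
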